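\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\av}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Finiteness of non-collapsed Calabi-Yau manifolds]{Finiteness of non-collapsed Calabi-Yau manifolds and a converse to the conjecture of Candelas and de la Ossa}
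\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension only finitely many deformation types of compact Calabi-Yau manifolds carry a Ricci-flat K\"ahler metric with diameter bounded above and volume bounded below. No polarization and no bound on the curvature tensor is assumed. As applications, we obtain diffeomorphism finiteness for non-collapsed K\"ahler-Einstein manifolds in all dimensions, and we show that every non-collapsed metric transition between strict Calabi-Yau manifolds is composed of birational contractions and flat projective deformations.
\end{abstract}

\maketitle

\section{\bf Introduction}\label{section1}

By Yau's theorem \cite{Ya}, each K\"ahler class of a Calabi-Yau manifold contains exactly one Ricci-flat K\"ahler metric. Two global questions have guided the study of these manifolds. Yau asked whether Calabi-Yau threefolds have finitely many deformation types. Reid \cite{Re} asked whether they are all linked by geometric transitions, that is, by birational contractions followed by smoothings. Candelas and de la Ossa \cite{CaO} predicted that such a transition is a continuous path of Ricci-flat metrics. Rong and Zhang \cite{RZ} confirmed this in the Gromov-Hausdorff topology, and Song \cite{S1} proved for conifolds that the singular space on the path is the contracted variety itself. Much more general and precise statements are now available (cf. \cite{DS, S2, HS, GSS}). These results start from a variety or from polarized manifolds, and describe the metrics. The purpose of this paper is to go in the opposite direction: we impose only a metric condition and recover the algebraic geometry.

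A Calabi-Yau manifold will mean a compact connected K\"ahler manifold with vanishing real first Chern class. A Ricci-flat K\"ahler metric $g$ on such a manifold $X$ of complex dimension $n$ is called \emph{$\kappa$-noncollapsed} if
$$\Vol(X,g)\geq \kappa\, \diam(X,g)^{2n}.$$
Our main result answers the finiteness question under this condition.

\begin{theorem}\label{main1}
For every $n$ and $\kappa>0$, the $n$-dimensional Calabi-Yau manifolds which admit a $\kappa$-noncollapsed Ricci-flat K\"ahler metric belong to finitely many deformation types. In particular they have finitely many diffeomorphism types.
\end{theorem}

When the K\"ahler class is integral and the diameter is bounded, this is known from the work of Koll\'ar and Matsusaka \cite{KMa} or of Donaldson and Sun \cite{DS}; see also \cite{Zh, LS1}. The general case cannot be reduced to that one by rational approximation of the K\"ahler class, since nothing controls the denominators. To our knowledge, even a bound for $b_2(X)$ in terms of $\kappa$ was not known for $n=3$. We show that a weak polarization of bounded degree always exists.

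\begin{theorem}\label{main2}
There is a constant $D=D(n,\kappa)$ with the following property. Let $g$ be a $\kappa$-noncollapsed Ricci-flat K\"ahler metric on a Calabi-Yau manifold $(X,J)$ of dimension $n$. Then $J$ can be joined, by a smooth path of $g$-parallel orthogonal complex structures, to a complex structure $J'$ such that $(X,J')$ is projective and carries a nef and big line bundle $L$ with $L^n\leq D$. If $h^{2,0}(X)=0$, one can take $J'=J$.
\end{theorem}

The change of complex structure is necessary, as a general $K3$ surface shows.

Cheeger's finiteness theorem \cite{Ch} assumes a bound on the sectional curvature. Its extensions in \cite{AC, JW} assume a scale-invariant integral bound on the curvature tensor. Cheeger and Naber \cite{CN} removed this assumption for manifolds of bounded Ricci curvature in real dimension four. For K\"ahler-Einstein metrics it can now be removed in every dimension.

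\begin{corollary}\label{main3}
Given $n$, $d$ and $v>0$, there are only finitely many deformation types of compact K\"ahler-Einstein manifolds of complex dimension $n$ with $|Ric|\leq 1$, $\diam\leq d$ and $\Vol\geq v$.
\end{corollary}

We next turn to transitions. Call a Calabi-Yau manifold $X$ \emph{strict} if $K_X$ is trivial and $h^{1,0}(X)=h^{2,0}(X)=0$. Every simply connected Calabi-Yau threefold is strict. The following theorem says that contraction and deformation account for all non-collapsed degenerations.

\begin{theorem}\label{main4}
Let $g_i$ be $\kappa$-noncollapsed Ricci-flat K\"ahler metrics of diameter one on strict Calabi-Yau $n$-folds $X_i$. After passing to a subsequence, the following hold.
\begin{enumerate}
\item[(a)] $(X_i,g_i)$ converges in the Gromov-Hausdorff topology to a normal projective variety $Z$ with canonical singularities and trivial canonical sheaf, equipped with a singular Ricci-flat K\"ahler metric in the sense of \cite{EGZ}.
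\item[(b)] There are an embedding $Z\subset \PP^N$ and crepant birational morphisms $X_i\rightarrow Y_i\subset\PP^N$ such that $Y_i$ converges to $Z$ in the Hilbert scheme.
\end{enumerate}
\end{theorem}

This gives a converse to the conjecture of Candelas and de la Ossa. The terms in the next statement are defined in section \ref{section2}.

\begin{corollary}\label{main5}
If two strict Calabi-Yau manifolds are joined by a continuous path of non-collapsed limits of strict Calabi-Yau manifolds, then their deformation types are joined by a finite chain of generalized geometric transitions.
\end{corollary}

The proof constructs $L$ from the topology of a Gromov-Hausdorff limit $Z$. A rational class on $Z$ close to the limiting K\"ahler class induces a class on $X_i$ with bounded denominator and bounded volume. The main point is that this class is nef, although $X_i$ may contain very small curves about which nothing is known. To prove it we lift holomorphic functions from $Z$ to $X_i$. Liu and Sz\'ekelyhidi \cite{LS2} constructed holomorphic functions on the tangent cones of unpolarized limits, by working on the cones themselves. Their theorem is our starting point, and we lift their functions by an iteration scheme.

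The paper is arranged as follows. Section \ref{section2} collects the background. Section \ref{section3} contains the estimates that lift holomorphic maps. Section \ref{section4} derives the local structure of $Z$ that we need. The main results are proved in section \ref{section5}, which ends with some open questions.

\bigskip

\section{\bf Calabi-Yau varieties and Gromov-Hausdorff limits}\label{section2}

We assume $n\geq2$ throughout, the case of elliptic curves being trivial. We write $d^c=\sqrt{-1}(\dbar-\partial)$, so that $d^c\re f=d\im f$ for holomorphic $f$. Hausdorff measure is denoted by $\cH^k$.

\bigskip

\noindent{\it \large Algebraic background.} A Calabi-Yau variety is a normal projective variety with canonical singularities and trivial canonical sheaf.

\begin{definition}
A deformation type of Calabi-Yau manifolds is incident to a Calabi-Yau variety $Z$ if $Z$ is the limit, in some Hilbert scheme, of Calabi-Yau varieties having crepant resolutions of that type. Two types are related by a generalized geometric transition if they are incident to the same $Z$.
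\end{definition}

In an ordinary geometric transition one type resolves $Z$ and the other smooths it. In a flop both resolve it.

We use the following two theorems. The first is \cite[Corollary 10]{MST}; see also \cite[Corollary 1.6]{Bi}. The second is due to Demailly and P\u{a}un \cite{DP}.

\begin{theorem}\label{bounded}
Given $n$ and $D$, the projective Calabi-Yau manifolds of dimension $n$ with a nef and big line bundle $L$ satisfying $L^n\leq D$ form a bounded family. Hence they have finitely many deformation types.
\end{theorem}

\begin{theorem}\label{DP}
A real $(1,1)$-class on a compact K\"ahler $n$-fold is nef if it is nonnegative on every closed positive current of bidimension $(1,1)$. A nef line bundle with $L^n>0$ is big, and the manifold is then projective.
\end{theorem}

The next lemma is well known (cf. \cite[\S 12.1]{KMo}).

\begin{lemma}\label{fibre}
Let $\mu:W\rightarrow Y$ be a projective resolution of a normal complex space with canonical singularities, and let $E$ be a fibre. Then $R^q\mu_*\OO_W=0$ for $q>0$ and $H^1(E,\RR)=0$. A class in $H^2(E,\RR)$ which vanishes on all curves in $E$ is zero.
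\end{lemma}

\begin{proof}
The first statement is Elkik's theorem (see \cite{Fu} for complex spaces). By the exponential sequence, $H^1(E,\ZZ)=0$ and every class in $H^2(E,\ZZ)$ is the Chern class of a line bundle. A numerically trivial line bundle on a projective scheme has torsion Chern class. So evaluation on curves is injective on rational cohomology, and hence on real cohomology.
\end{proof}

\medskip

\noindent{\it \large Limit spaces.} Consider pointed compact Ricci-flat K\"ahler $n$-folds $(X_i,g_i,J_i,x_i)$, with K\"ahler forms $\omega_i$, parallel holomorphic volume forms $\Omega_i$ of unit length, and $\Vol B(x_i,1)\geq v>0$. By \cite{CC, CCT}, a subsequence has a pointed Gromov-Hausdorff limit $Z$ with the properties below. We then call $X_i\rightarrow Z$ a \emph{convergent sequence}.

\begin{enumerate}
\item[(Z1)] $Z=\cR\sqcup\cS$, where $\cS$ is closed of Hausdorff dimension at most $2n-4$, and $\cR$ is a smooth manifold on which $(g_i,J_i,\omega_i,\Omega_i)$ converges locally smoothly to a Ricci-flat K\"ahler structure $(g,J,\omega,\Omega)$. Volumes converge, and $Z$ satisfies volume comparison and the Poincar\'e inequality. $Z$ is the metric completion of $\cR$, and $U\cap\cR$ is connected whenever $U\subset Z$ is open and connected.

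\item[(Z2)] Since $\cH^{2n-3}(\cS)=0$, on any compact set there are cut-off functions $0\leq\eta_j\leq1$ which vanish near $\cS$, tend to $1$ on $\cR$, and satisfy $\|d\eta_j\|_{L^3}\rightarrow0$.

\item[(Z3)] If $r^{-2n}\Vol B(o,r)$ is constant in $r$, then $Z$ is a metric cone with vertex $o$. This applies to tangent cones, which are themselves limits of convergent sequences.
\end{enumerate}

On the regular part of such a cone, $r\partial_r$ is holomorphic and $Jr\partial_r$ is a Killing field of length $r$ preserving $r$. Its flow preserves volume and $\cH^{2n-1}(\cS)=0$, so almost every orbit stays in $\cR$ for all time. Thus almost every $x\in\cR$ lies on a holomorphic orbit $\CC\ni\zeta\mapsto\zeta\cdot x$ with $r(\zeta\cdot x)=e^{\re\zeta}r(x)$.

A path $Z_t$, $t\in[0,1]$, of compact limit spaces is \emph{continuous} if, as $t\rightarrow t_0$, $Z_t$ converges to $Z_{t_0}$ in the Gromov-Hausdorff topology and $(g,J)$ converges locally smoothly on the regular part of $Z_{t_0}$.

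\begin{definition}
A holomorphic function on an open set $U\subset Z$ is a holomorphic function on $U\cap\cR$ which is bounded near each point of $U$. It lifts on $U$ if it is a locally uniform limit, under the Gromov-Hausdorff approximations, of holomorphic functions on open subsets of $X_i$.
\end{definition}

The following is \cite[Theorem 1]{LS2}. It requires no polarization.

\begin{theorem}\label{LS}
Every tangent cone of $Z$ is mapped homeomorphically onto a normal affine variety in some $\CC^N$ by holomorphic functions.
\end{theorem}

\medskip

\noindent{\it \large Harmonic approximation.} Let $X$ be one of the manifolds above and let $B_0=B(x_0,R_0)$, where $\Vol B(x_0,1)\geq v$. On $B_0$ the Sobolev, Poincar\'e, mean value and weak Harnack inequalities and the Cheng-Yau gradient estimate hold with constants depending only on $n,v,R_0$. If $f$ is harmonic, then $\nabla^*\nabla\dbar f=0$ because $Ric=0$. So $\dbar f$ satisfies the mean value and Caccioppoli inequalities too.

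\begin{lemma}\label{replace}
Let $U'\Subset U\subset B_0$ and $f\in C^\infty(U)$. There is a harmonic function $\tilde f$ on $U'$ with
$$\|f-\tilde f\|_{W^{1,2}(U')}\leq C(n,v,R_0)\|\dbar f\|_{L^2(U)}.$$
\end{lemma}

\begin{proof}
Take $0\leq\chi\leq1$ supported in $U$ and equal to $1$ on $U'$. Solve $\dbar^*\dbar w=\dbar^*(\chi\dbar f)$ on the compact manifold $X$, with $\int_{B_0}w=0$. Then $\|dw\|^2=2\|\dbar w\|^2\leq2\|\chi\dbar f\|^2$. Set $\tilde f=f-w$ and use the Poincar\'e inequality on $B_0$.
\end{proof}

\begin{lemma}\label{approx}
Let $f$ be holomorphic on $U\subset Z$. Near any compact subset of $U$, $f$ is the uniform limit of uniformly Lipschitz harmonic functions $f_i$ on $X_i$ with $\sup|\dbar f_i|\rightarrow0$. In particular $f$ extends to a locally Lipschitz function on $U$.
\end{lemma}

\begin{proof}
Transplant $\eta_{j}f$ to $X_i$, with $j=j(i)\rightarrow\infty$ slowly. The resulting functions are locally bounded and their $\dbar$ tends to zero in $L^2_{loc}$. Apply Lemma \ref{replace} and the interior estimates above.
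\end{proof}

\bigskip

\section{\bf Estimates}\label{section3}

For a map $F=(F^1,\dots,F^N)$ with $N\geq n$, define the Jacobian $h_F$ by
$$\partial F^1\wedge\dots\wedge\partial F^n=h_F\,\Omega.$$
This section is devoted to the following statement.

\begin{proposition}\label{lift}
Let $X_i\rightarrow Z$ be a convergent sequence, and let $F$ be a holomorphic map from an open subset of $Z$ to $\CC^N$. Suppose that $\{|F|\leq1\}$ is compact and that $h_F$ does not vanish identically on any nonempty open set. Then $F$ lifts on $\{|F|<1\}$.
\end{proposition}

H\"ormander's theorem does not apply directly, because $\omega_i$ need not have a potential on any ball of definite size, and we have no pseudoconvex domain of definite size in $X_i$. However, an almost holomorphic map defines an almost pseudoconvex domain, and on this domain we can correct the map so that the error becomes much smaller. Repeating the process gives a rapidly convergent iteration on shrinking domains, in the manner of Webster's proof of the Newlander-Nirenberg theorem \cite{We}.

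We work on one manifold $X$, inside the ball $B_0$. Constants depend only on $n,v,R_0$, on $N$, and on a Lipschitz bound $\Lambda\geq1$ for the maps considered. We multiply $\Omega$ by a constant so that $|h_F|\leq1$ whenever $|dF|\leq\Lambda$.

\bigskip

\noindent{\it \large A three circle estimate.} We first show that an almost holomorphic function cannot be very small on most of a small ball. Three circle arguments in this setting go back to \cite{Liu, DS}.

\begin{lemma}\label{three}
There exist $C$ and $s_0>0$ with the following property. Let $x\in B_0$, $0<2\rho\leq s\leq s_0$, $A\geq1$ and $0<\delta\leq\min(\rho^{2n},e^{-A})$. Let $h$ be smooth on $B(x,3s)$ with
$$|h|\leq1,\qquad \|\dbar h\|_{L^2(B(x,3s))}\leq\delta^4,\qquad\|h\|_{L^2(B(x,s))}\geq e^{-A}.$$
Then
$$\av_{B(x,\rho)}\big|\log(|h|+\delta)\big|\leq CA\,(s/\rho)^{1/8}.$$
\end{lemma}

\begin{proof}
\noindent{\it Step 1.} Lemma \ref{replace} gives $\tilde h$ harmonic on $B(x,5s/2)$ with $\|h-\tilde h\|_{W^{1,2}}\leq C\delta^4$. On $B(x,2s)$ we have
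$$|\tilde h|\leq C,\quad |d\tilde h|\leq Cs^{-1},\quad|\dbar\tilde h|\leq Cs^{-n}\delta^4,\quad\|\nabla\dbar\tilde h\|_{L^2}\leq Cs^{-1}\delta^4.$$
Put $u=\log(|\tilde h|^2+\delta^2)-C\leq0$. Since $\log(|z|^2+\delta^2)$ is subharmonic on $\CC$, the negative part of $dd^cu$ is at most $C(\delta^{-1}|\nabla\dbar\tilde h|+\delta^{-2}|d\tilde h||\dbar\tilde h|)$. The first term does not occur in $\Delta u$, as $\tilde h$ is harmonic. So for small $s_0$,
\begin{equation}\label{almost}
\Delta u\geq-1\ \text{ on }B(x,2s),\qquad\int_{B(x,2s)}|(dd^cu)_-|\leq\rho^{2n}.
\end{equation}
Let $m(r)=\sup_{B(x,r)}u$ and $I(r)=1+m(r)-m(r/2)$. The lower bound on $h$ gives $m(s)\geq-CA$, so $I(2s)\leq CA$. For $r\leq2s$ and $\frac12\leq\vartheta<1$, the weak Harnack inequality gives
\begin{equation}\label{harnack}
\av_{B(x,\vartheta r)}(m(r)-u)\leq C_\vartheta I(r).
\end{equation}
In particular $I(r/2)\leq CI(r)$.

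\medskip

\noindent{\it Step 2.} Let $\Theta(r)=r^{-2n}\Vol B(x,r)$. We claim that there is $\eta>0$ such that
\begin{equation}\label{doubling}
I(r/2)\leq2^{1/8}I(r)
\end{equation}
whenever $\rho\leq r\leq\min(2s,\eta)$ and $\Theta(\eta r)-\Theta(r/\eta)\leq\eta$.

Otherwise take counterexamples with $\eta\rightarrow0$ and rescale $r$ to $1$. By (Z3) a subsequence converges to a cone. The functions $u_j=(u-m(r))/I(r)$ are nonpositive on the unit ball. By (\ref{almost}) and (\ref{harnack}), they subconverge in $L^1_{loc}(B(o,1)\cap\cR)$ to a plurisubharmonic function $u_\infty\leq0$. Let $M(\vartheta)$ be its supremum on $B(o,\vartheta)\cap\cR$. The three lines theorem, applied on the orbits $\zeta\cdot x$, shows that $M$ is convex in $\log\vartheta$. Hence $M$ is continuous on $(0,1)$ and
$$M(1/2)-M(1/4)\leq-M(1/2).$$
The suprema $m_j(\vartheta)$ of $u_j$ converge to $M(\vartheta)$. The lower bound is clear. For the upper bound, if $\vartheta<\vartheta'<1$, then the bounded function $(u_j-M(\vartheta'))_+$ tends to zero in $L^1$ on the ball of radius $\vartheta'$, and the mean value inequality applies. Therefore
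$$\frac{I(r/2)}{I(r)}=\frac1{I(r)}+m_j(1/2)-m_j(1/4)\leq\frac1{I(r)}-m_j(1/2)+o(1)=1+o(1),$$
a contradiction.

\medskip

\noindent{\it Step 3.} Since $\Theta$ is monotone and bounded, (\ref{doubling}) holds for all but a bounded number of the radii $r=2^{1-j}s\geq\rho$. So $I(r)\leq CA(s/r)^{1/8}$ for all these radii, and summing gives the same bound for $|m(r)|$. By (\ref{harnack}), $\av_{B(x,\rho)}|u|\leq CA(s/\rho)^{1/8}$. Finally $|\log(|h|+\delta)-\log(|\tilde h|+\delta)|\leq|h-\tilde h|/\delta$, which has bounded average on $B(x,\rho)$.
\end{proof}

\medskip

\noindent{\it \large A weighted Bochner inequality.} For a $(0,1)$-form $\alpha$, let $V^j=g^{j\bar k}\alpha_{\bar k}$ be the dual vector field. Write $\dv V=\nabla_jV^j$ and $\nabla''V=(\nabla_{\bar k}V^j)$. The next lemma is a twisted Bochner-Kodaira inequality of Donnelly-Fefferman type (cf. \cite{Ber}). It is essential for us that the error involves only first derivatives of $F$.

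\begin{lemma}\label{bochner}
Let $F:U\rightarrow\{|z|<a\}\subset\CC^N$ be smooth and proper, with $a\leq1$, $|dF|\leq\Lambda$ and $|\dbar F|\leq\ve\leq1$. Put $t=a^2-|F|^2$. If $\alpha$ is smooth on $U$ with $\dbar\alpha=0$, and $E=t^{-2}\dv(t^3V)$, then
$$\int_U\big(t^5|\nabla''V|^2+t^4|VF|^2\big)\leq C\int_Ut^3\big(|E|^2+\ve|V|^2\big).$$
\end{lemma}

\begin{proof}
Assume the right side is finite. We may replace $t$ by the compactly supported function $(t-b)_+$ and let $b\downarrow0$ at the end. Indeed $E=t\dv V+3Vt$ is then replaced by a function dominated by $|E|+C|V|$. So we can integrate by parts freely.

Since $Ric=0$ and $\dbar\alpha=0$,
$$\nabla_j\nabla_{\bar k}(V^j\overline{V^k})=|\dv V|^2+2\re\overline V(\dv V)+|\nabla''V|^2.$$
Integrating against $\sigma=t^5$ gives
$$\int\sigma|\nabla''V|^2=\int\Big(\sigma|\dv V|^2+2\re(\dv V\cdot\overline{V\sigma})+\sigma_{j\bar k}V^j\overline{V^k}\Big).$$
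With $y=Vt$ and $t\dv V=E-3y$, the right side equals
$$\int t^3\big(|E|^2+4\re E\bar y-|y|^2\big)+5\int t^4t_{j\bar k}V^j\overline{V^k}.$$
The first integrand is at most $5t^3|E|^2$. In the second,
$$t_{j\bar k}V^j\overline{V^k}\leq-|VF|^2-2\re\big(\overline F\cdot F_{j\bar k}V^j\overline{V^k}\big).$$
Moving $\nabla_j$ off $F_{j\bar k}$, we obtain
$$\Big|\int t^4\,\overline F\cdot F_{j\bar k}V^j\overline{V^k}\Big|\leq C\ve\int\big(t^3|V|^2+t^3|E||V|+t^4|V||\nabla''V|\big).$$
The lemma follows from the Cauchy-Schwarz inequality.
\end{proof}

\medskip

\noindent{\it \large The iteration.} A small constant $\lambda\in(0,1/2)$ will be fixed in the next proof.

\begin{definition}\label{chart}
Let $s>0$ and $\ve=e^{-1/s}$. An $s$-chart of radius $a\leq1$ is a proper map $F$ from an open set $U\subset B_0$ to $\{|z|<a\}\subset\CC^N$, with harmonic components, such that
\begin{enumerate}
\item[(a)] $|dF|\leq\Lambda-s$ and $|\dbar F|\leq\ve$;
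\item[(b)] $\|h_F\|_{L^2(B(x,\rho))}\geq\exp(-\rho^{-1/2})+\ve^{1/4}$ if $B(x,s)\subset U$ and $\lambda s\leq\rho\leq s$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{step}
There exist $\lambda$ and $s_1>0$ such that the following holds. Let $F$ be an $s$-chart of radius $a>10\Lambda s$ on $U$, with $s\leq s_1$. Then there is a $(5s/6)$-chart $F'$ of radius $a-9\Lambda s$, on an open set $U'$, with
$$\{|F|<a-10\Lambda s\}\subset U'\subset U,\qquad|F'-F|+|dF'-dF|\leq\ve^{1/3}.$$
\end{proposition}

\begin{proof}
Let $U_k=\{|F|<a-k\Lambda s\}$. By properness, $B(x,s)\subset U_{k-1}$ for $x\in U_k$. Write $h=h_F$, $\delta=\ve^{1/8}$ and $r=s^3$. For small $s$, any fixed power of $s^{-1}$ is absorbed by any fixed positive power of $\ve$, and we use this repeatedly.

\medskip

\noindent{\it Step 1.} Let $x\in U_4$. The Caccioppoli inequality for $\dbar F$ gives $\|\dbar h\|_{L^2(B(x,3s))}\leq C\ve\leq\delta^4$. By (b), Lemma \ref{three} applies with $A=s^{-1/2}$:
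\begin{equation}\label{avg}
\av_{B(x,\rho)}\big|\log(|h|+\delta)\big|\leq C_0s^{-3/8}\rho^{-1/8},\qquad r\leq\rho\leq s/2.
\end{equation}
For $\rho=r$ the right side is $C_0s^{-3/4}$, while $|\log\delta|=1/(8s)$. Hence
\begin{equation}\label{thick}
G=\{|h|\geq\delta\}\ \text{ contains at least half the volume of }B(x,r).
\end{equation}
Fix $\lambda$ with $C_0\lambda^{3/8}\leq1/4$. For $\lambda s/2\leq\rho\leq\lambda s$, (\ref{avg}) shows that $|h|+\delta\geq\exp(-\frac12\rho^{-1/2})$ on half of $B(x,\rho)$. So for small $s$ and $x\in U_4$, the inequality in (b) holds in the larger range $\lambda s/2\leq\rho\leq s$.

\medskip

\noindent{\it Step 2.} Let $t=a^2-|F|^2$ and let $f$ be a component of $F$. Let $w$ minimize
$$\int_Ut^3\big(|\dbar f-\dbar w|^2+\ve|w|^2\big)$$
over the Hilbert space of functions for which this is finite. Put $\alpha=\dbar(f-w)$, with dual vector field $V$. The Euler-Lagrange equation $\dv(t^3V)=-\ve t^3w$ is elliptic, so $w$ is smooth in $U$. Comparison with $w=0$ gives
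\begin{equation}\label{energy}
\int_Ut^3|V|^2\leq C\ve^2,\qquad\int_Ut^3|w|^2\leq C\ve.
\end{equation}
Lemma \ref{bochner} applies with $E=-\ve tw$, and its right side is at most $C\ve^3$. We have $t\geq s^2$ on $U_5$, and $|VF|\geq C^{-1}|h||V|$. Therefore
\begin{equation}\label{good}
\int_{U_5}|\nabla''V|^2+\int_{U_5\cap G}|V|^2\leq Cs^{-10}\delta^{-2}\ve^3=Cs^{-10}\ve^{11/4}.
\end{equation}

\medskip

\noindent{\it Step 3.} We extend this estimate from $G$ to all of $U_6$. Let $\chi$ be a Lipschitz function supported in $\overline{U_5}$. Cover $\overline{U_5}$ by balls of radius $r$ with bounded overlap, and apply the Poincar\'e inequality to $|\chi V|$ on each of them. Since $Ric=0$, we have $\|\nabla(\chi V)\|^2=2\|\nabla''(\chi V)\|^2$. So (\ref{thick}) gives
\begin{equation}\label{poincare}
\int\chi^2|V|^2\leq Cr^2\int|\nabla''(\chi V)|^2+C\int_G\chi^2|V|^2.
\end{equation}
Let $\tau=\min\{\Lambda^{-1}(a-5\Lambda s-|F|)_+,\,s\}$ and take
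$$\chi=(e^{c\tau/r}-1)e^{-cs/r}.$$
Then $0\leq\chi\leq1$, $\chi\geq1/2$ on $U_6$, and $r|d\chi|\leq c(\chi+e^{-cs/r})$. For a small fixed $c>0$, the term $Cc^2\int\chi^2|V|^2$ arising in (\ref{poincare}) can be absorbed. By (\ref{energy}) and (\ref{good}),
$$\int_{U_6}|\alpha|^2\leq Cs^{-10}\big(\ve^{11/4}+e^{-2c/s^2}\ve^2\big)\leq\ve^{5/2}.$$

\medskip

\noindent{\it Step 4.} Apply Lemma \ref{replace} to each $f-w$, with $U_7\Subset U_6$. This gives a harmonic map $F'$ on $U_7$ with
$$\|\dbar F'\|_{L^2(U_7)}\leq C\ve^{5/4},\qquad\|F'-F\|_{L^2(U_7)}\leq Cs^{-3}\ve^{1/2}.$$
By the interior estimates, on $U_8$ we have
$$|\dbar F'|\leq\ve^{6/5}=e^{-6/(5s)},\qquad|F'-F|+|dF'-dF|\leq\ve^{1/3}.$$
Let $U'=\{x\in U_8:|F'(x)|<a-9\Lambda s\}$. It is relatively compact in $U_8$ and contains $U_{10}$, so $F'$ is proper on $U'$. Condition (a) holds with $5s/6$ in place of $s$. Condition (b) follows from Step 1, because $|h_{F'}-h|\leq C\ve^{1/3}$ and $\ve^{1/4}-C\ve^{1/3}\geq(\ve^{6/5})^{1/4}$.
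\end{proof}

\begin{proof}[Proof of Proposition \ref{lift}]
Let $F_i$ be the harmonic approximations of Lemma \ref{approx} on a compact neighborhood of $\{|F|\leq1\}$. Choose $\Lambda$ with $|dF_i|\leq\Lambda-1$. For large $i$, $F_i$ maps $U_i=\{|F_i|<1\}$ properly to the unit ball.

Fix a small $s_*>0$. By compactness, the assumption on $h_F$ and smooth convergence on $\cR$, there is $A\geq 1$ such that $\|h_{F_i}\|_{L^2(B(x,s_*))}\geq e^{-A}$ for all $x\in U_i$ and all large $i$. Also $\|\dbar h_{F_i}\|_{L^2}\rightarrow0$. Lemma \ref{three}, applied with some $\delta_i\rightarrow0$, gives
$$\|h_{F_i}\|_{L^2(B(x,\rho))}\geq C^{-1}\rho^n\big(\exp(-C\rho^{-1/8})-\delta_i\big)$$
for $\delta_i^{1/2n}\leq\rho\leq s_*/2$, with $C$ independent of $i$ and $\rho$. So for each small $s$, $F_i$ is an $s$-chart of radius $1$ once $i$ is large.

Apply Proposition \ref{step} repeatedly, with parameters $(5/6)^js$. The resulting maps are all defined on $\{|F_i|<1-Cs\}$. They converge there in $C^1$ to a holomorphic map within distance $s$ of $F_i$. Now let $s\rightarrow0$ slowly as $i\rightarrow\infty$.
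\end{proof}

\bigskip

\section{\bf Local structure of the limit}\label{section4}

For polarized sequences, the complex structure of $Z$ is described in \cite{DS}. In this section we derive from Proposition \ref{lift} the version without polarization that is needed for the finiteness theorem.

\begin{theorem}\label{local}
Let $X_i\rightarrow Z$ be a convergent sequence.
\begin{enumerate}
\item[(a)] Every germ of a holomorphic function on $Z$ lifts, on a neighborhood which does not depend on the sequence.
\item[(b)] With its sheaf of holomorphic functions, $Z$ is a normal complex space with canonical singularities. Its smooth locus is $\cR$, and $\Omega$ generates its canonical sheaf.
\item[(c)] Locally on $Z$, $\omega=dd^cu$ for a continuous strictly plurisubharmonic function $u$ with $du\in L^2$.
\end{enumerate}
\end{theorem}

Fix $p\in Z$. We first transfer the coordinates of the tangent cones to $Z$.

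\begin{lemma}\label{maps}
There is $\Lambda$ such that for every small $r$ there is a holomorphic map $F_r:B(p,2r)\rightarrow\CC^N$, $N\leq\Lambda$, with the following properties.
\begin{enumerate}
\item[(a)] $F_r(p)=0$, $|dF_r|\leq\Lambda/r$, and $|F_r|>1$ outside $B(p,r)$.
\item[(b)] Let $U_r$ be the component of $\{|F_r|<1\}$ containing $p$. On some nonempty open subset of $U_r\cap\cR$, $F_r$ is an immersion and $F_r^{-1}(F_r(x))=\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Otherwise there are $r_j\rightarrow0$ for which no such map exists with $\Lambda=j$. We may assume that $(Z,r_j^{-1}d,p)$ converges to a tangent cone with vertex $o$. Let $z$ be the embedding of Theorem \ref{LS}, normalized so that $z(o)=0$ and $|z|>2$ outside $B(o,1/2)$. It is injective, so it has generic rank $n$.

Apply Proposition \ref{lift} to a small multiple of $z$. It shows that $z$ lifts on $B(o,4)$ along every sequence $(X_{i(j)},r_j^{-2}g_{i(j)})$ in which $i(j)$ grows fast enough. Hence, given $\epsilon>0$, for all large $j$ and then all large $i$ there is a holomorphic map on $B(p_i,3r_j)\subset X_i$ within $\epsilon$ of $z$, where $p_i\rightarrow p$. Letting $i\rightarrow\infty$, we obtain holomorphic maps on $B(p,3r_j)$ which converge uniformly to $z$. After a translation they satisfy (a) with a fixed $\Lambda$. They satisfy (b) near a regular point, close to $o$, at which $z$ is an immersion. This is a contradiction.
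\end{proof}

We order the components of $F_r$ so that $h_{F_r}\not\equiv0$. If $f$ is holomorphic near $p$, then Proposition \ref{lift} applies to $(F_r,\epsilon f)$ for small $r$ and $\epsilon$. This proves Theorem \ref{local}(a).

\begin{lemma}\label{jacobian}
If $F$ is a holomorphic map from a neighborhood of $q\in Z$ to $\CC^n$ and $h_F(q)\neq0$, then $q\in\cR$.
\end{lemma}

\begin{proof}
Lift $F$ to holomorphic maps $F_i$. Their Jacobians are bounded holomorphic functions, so they converge uniformly to $h_F$. Thus $dF_i$ and $(dF_i)^{-1}$ are uniformly bounded on a ball of fixed radius about $q_i\rightarrow q$. By lifting radial segments, $F_i$ has a local inverse on a Euclidean ball of fixed radius. In these coordinates $g_i$ is a Ricci-flat K\"ahler metric uniformly equivalent to the Euclidean one. Calabi's estimate bounds its curvature on a smaller fixed ball, so $q\in\cR$.
\end{proof}

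\begin{lemma}\label{stein}
The restriction of $F_r$ to $U_r$ is the composition of a proper surjection $\phi_r:U_r\rightarrow Y_r$ onto a normal complex space and a finite holomorphic map. Moreover:
\begin{enumerate}
\item[(a)] $(\phi_r)_*\OO_{U_r}=\OO_{Y_r}$, the fibres of $\phi_r$ are connected, and the fibre through $p$ is $\{p\}$.
\item[(b)] $\phi_r$ maps $U_r^\circ=\{h_{F_r}\neq0\}\subset\cR$ biholomorphically onto a Zariski open set $Y_r^\circ$.
\item[(c)] $Y_r$ has canonical singularities and $\Omega$ generates its canonical sheaf.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $r$. The map $F$ is proper and Lipschitz from $U$ to the unit ball. So $\Sigma=F(U\cap\cS)$ is closed and $\cH^{2n-3}(\Sigma)=0$. As $F$ is an immersion on the connected manifold $U^\circ$, the manifold $U\setminus F^{-1}(\Sigma)$ is connected and dense in $U$. By Remmert's theorem and Lemma \ref{maps}(b), it is a proper modification of an irreducible $n$-dimensional analytic set in the complement of $\Sigma$. By Shiffman's theorem \cite{Sh}, the closure $F(U)$ of this set is analytic, since $\cH^{2n-1}(\Sigma)=0$. Let $Y$ be its normalization.

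On $U\cap\cR$, $F$ factors through a holomorphic map $\phi$ to $Y$. Locally over $F(U)$, $Y$ is embedded by bounded holomorphic functions. So $\phi$ extends to a locally Lipschitz map on $U$ by Lemma \ref{approx}, and it is proper and onto. A holomorphic function on $\phi^{-1}(O)$, for $O\subset Y$ open, descends to the part of $O$ which is not over $\Sigma$. It is locally bounded on $O$. It extends to $O$, because $Y$ is normal and closed $\cH^{2n-1}$-null sets are removable for bounded holomorphic functions. Thus $\phi_*\OO_U=\OO_Y$. In particular, a function holomorphic near a fibre is constant on it, and the fibres are connected.

Suppose that the fibre through $p$ has a farthest point at distance $\rho>0$ from $p$. Then $\rho<r$, and $F_\rho$ is holomorphic near this fibre but not constant on it. This is impossible, so (a) holds. Statement (b) follows from (a) and Lemma \ref{jacobian}.

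Away from $\Sigma$, the modification $\phi$ is an isomorphism outside a set of codimension two in $Y$. No divisor of $Y$ lies over $\Sigma$. So $\Omega$ has neither zeros nor poles along divisors of $Y$. It is square integrable, so it extends holomorphically to every resolution of $Y$. This proves (c).
\end{proof}

We do not yet know that $\phi_r$ is injective near $p$, since nontrivial fibres could accumulate at $p$. This will be excluded by a potential for $\omega$.

\begin{proposition}\label{potential}
Near $p$ there is a continuous function $u$, smooth on $\cR$, with $du\in L^2$ and $dd^cu=\omega$ on $\cR$.
\end{proposition}

\begin{proof}
Fix $\phi=\phi_r:U\rightarrow Y$ and let $y=\phi(p)$. We shrink $Y$ around $y$ when necessary. By (Z2), the direct image of $\omega$ under a proper holomorphic map is a closed positive current. Let $T=\phi_*\omega$.

\medskip

\noindent{\it Step 1.} We show that the Lelong number $\nu(T,y)$ vanishes. For $\rho<r$, the map $F_\rho$ defines a holomorphic germ on $(Y,y)$. It has an isolated zero at $y$, by Lemma \ref{stein} at the scale $\rho$. Demailly's comparison theorem \cite[III.7.1]{D1} and Lelong's monotonicity on the unit ball give
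$$\nu(T,y)\leq\nu\big((F_\rho)_*(\omega|_{U_\rho}),0\big)\leq C\int_{U_\rho}\omega\wedge(dd^c|F_\rho|^2)^{n-1}\leq C\rho^2.$$
So $\nu(T,y)=0$. Let $\pi$ be a finite map from $Y$ onto a ball in $\CC^n$ with $\pi^{-1}(0)=\{y\}$, and write $\pi_*T=dd^cw$. By the {\L}ojasiewicz inequality and the comparison theorem again, $\nu(w,0)=0$.

\medskip

\noindent{\it Step 2.} Let $\mu:W\rightarrow Y$ be a projective resolution which is an isomorphism over $Y^\circ$. Put $E=\mu^{-1}(y)$ and $\tilde w=w\circ\pi\circ\mu$. On $\mu^{-1}(Y^\circ)\simeq U^\circ$ we have $\omega\leq dd^c\tilde w$. By the Skoda-El Mir theorem, the trivial extension $T_W$ of $\omega$ is a closed positive current on $W$, and so is $T'=dd^c\tilde w-T_W$.

Pull-back by a holomorphic map of generically maximal rank preserves the vanishing of Lelong numbers \cite{Fa}. So both $T_W$ and $T'$ have zero Lelong number at every point of $E$. By Demailly's regularization \cite{D2}, applied in a neighborhood of $E$, both have nonnegative degree on every curve in $E$. Their sum is exact, so these degrees are zero. By Lemma \ref{fibre}, $T_W$ is exact near $E$, and then $T_W=dd^cu$ because $R^1\mu_*\OO_W=0$.

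\medskip

\noindent{\it Step 3.} We regard $u$ as a function on $U^\circ$. The meromorphic map $\mu^{-1}\circ\phi$ from $U\cap\cR$ to $W$ is holomorphic outside an analytic set of codimension two. It pulls back a holomorphic $n$-form to the nowhere vanishing form $\Omega$, so it is a local biholomorphism there. Since $T_W$ puts no mass on analytic sets, $dd^cu=\omega$ there. Pluriharmonic functions extend across analytic sets of codimension two, so $u$ is smooth on $U\cap\cR$ and $dd^cu=\omega$.

In particular $\Delta u$ is constant. Also $u\in L^6_{loc}(U)$, because $u$ is plurisubharmonic on $W$ and $\Omega$ is holomorphic on $W$. Hence $\int u^2|d\eta_j|^2\rightarrow0$ locally, for the functions in (Z2). The Caccioppoli inequality now shows that $u\in W^{1,2}_{loc}(U)$ and that its equation holds weakly across $\cS$. The De Giorgi-Nash-Moser theory applies on $Z$ by (Z1), so $u$ is continuous.
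\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Shrink $Y$ so that $u$ is defined on $U=\phi^{-1}(Y)$. We claim that $\phi$ is injective. Suppose a fibre $E$ has more than one point, and let $q$ be a maximum point of $u|_E$. Apply Lemma \ref{stein} at $q$ to obtain $\phi':U'\rightarrow Y'$ with $U'\subset U$. After shrinking, embed $Y'$ in a Euclidean space with coordinates $z$, so that $\phi'(q)=0$.

The map $\phi|_{U'}$ factors through $Y'$, so $E\cap U'$ is the preimage of an analytic set $E'\subset Y'$. Since $E$ is connected and $(\phi')^{-1}(0)=\{q\}$, $E'$ has positive dimension at $0$. As $\phi'$ is Lipschitz, $u-c|z|^2$ is plurisubharmonic on $(Y')^\circ$ for some $c>0$. It is bounded, so its upper limit is a plurisubharmonic function $\hat u$ on the normal space $Y'$. By continuity of $u$, we have $\hat u(0)=u(q)$ and $\hat u\leq u(q)-c|z|^2$ on $E'$. This contradicts the maximum principle on $E'$.

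So $\phi$ is a homeomorphism which identifies the sheaves of holomorphic functions. At a smooth point of $Y$, local coordinates have nonzero Jacobian by Lemma \ref{stein}(c), so the point is in $\cR$ by Lemma \ref{jacobian}. This proves (b). The inequality $dd^cu\geq c\,dd^c|z|^2$ and Proposition \ref{potential} give (c).
\end{proof}

\bigskip

\section{\bf Proof of Theorem \ref{main1} and its applications}\label{section5}

\noindent{\it \large Nef classes from the limit.} Let $X_i\rightarrow Z$ be a convergent sequence with $Z$ compact. Let $\theta$ be any K\"ahler form on the complex space $Z$, given by local potentials which are restrictions of smooth strictly plurisubharmonic functions under local embeddings. By Lemma \ref{fibre}, pluriharmonic functions on $Z$ are locally real parts of holomorphic functions.

Cover $Z$ by the open stars $U_\alpha$ of a sufficiently fine triangulation. By Theorem \ref{local}(a) we can choose the following data, independently of the sequence:
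\begin{enumerate}
\item[(i)] holomorphic embeddings $z^\alpha$ of neighborhoods of $\overline{U_\alpha}$ which lift, and potentials $u_\alpha=\Phi_\alpha\circ z^\alpha$ of $\theta$ with $\Phi_\alpha$ smooth and strictly plurisubharmonic;
\item[(ii)] holomorphic functions $f_{\alpha\beta}=-f_{\beta\alpha}$ near $\overline{U_\alpha\cap U_\beta}$ which lift, with $\re f_{\alpha\beta}=u_\alpha-u_\beta$;
\item[(iii)] smooth functions $\rho_\alpha\geq0$ of $z^\alpha$, compactly supported in $U_\alpha$, with $\sum\rho_\alpha>0$.
\end{enumerate}
The constants $c_{\alpha\beta\gamma}=\im(f_{\alpha\beta}+f_{\beta\gamma}+f_{\gamma\alpha})$ form a real $2$-cocycle $c$ of the triangulation. Put $\chi_\alpha=\rho_\alpha/\sum_\beta\rho_\beta$. To a real $2$-cocycle $e$ we associate the Whitney form
$$\xi(e)=\sum_{\alpha,\beta,\gamma}e_{\alpha\beta\gamma}\,\chi_\alpha\,d\chi_\beta\wedge d\chi_\gamma.$$
It is closed, and its class is integral if $e$ is integral. Since $\sum\chi_\alpha=1$, we have $\xi(c)=\sum\im f_{\beta\gamma}\,d\chi_\beta\wedge d\chi_\gamma$, and hence
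\begin{equation}\label{derham}
\xi(c)-\theta=d\Big(\sum_{\beta,\gamma}\im f_{\beta\gamma}\,\chi_\beta\,d\chi_\gamma-\sum_\gamma\chi_\gamma\,d^cu_\gamma\Big).
\end{equation}

Substituting the lifts $z_i^\alpha$ for $z^\alpha$ defines functions $u_{\alpha,i}$, a partition of unity $\chi_{\alpha,i}$ and closed forms $\xi_i(e)$ on $X_i$. The lifts are uniformly Lipschitz, so
\begin{equation}\label{bound}
|\xi_i(e)|\leq C|e|,\qquad\xi_i(e)\rightarrow\xi(e)\ \text{ on }\cR.
\end{equation}
For large $i$ the class of $\xi_i(e)$ depends only on $e$ and on the Gromov-Hausdorff approximation, since one can interpolate linearly between two such partitions of unity.

\begin{proposition}\label{nef}
There is $\epsilon>0$ such that for all large $i$, all cocycles $e$ with $|e-c|<\epsilon$, and all closed positive currents $T$ of bidimension $(1,1)$ on $X_i$,
$$T(\xi_i(e))\geq0.$$
\end{proposition}

\begin{proof}
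We work on $X_i$ and omit the index $i$ from the lifts. Instead of the area of $T$ we use the degenerate mass
$$M=\sum_\alpha\int_{\operatorname{supp}\chi_\alpha}T\wedge dd^c|z^\alpha|^2.$$
The $\chi_\alpha$ are fixed smooth functions of the holomorphic maps $z^\beta$. So the measures obtained by wedging $T$ with $d\chi_\beta\wedge d\chi_\gamma$, $d\chi_\beta\wedge d^c\chi_\gamma$ or $dd^c\chi_\gamma$ have total variation at most $CM$. In particular
$$|T(\xi_i(e))-T(\xi_i(c))|\leq C|e-c|M.$$

On $X_i$, the identities for $c_{\alpha\beta\gamma}$ and $\re f_{\alpha\beta}$ hold up to errors which tend to zero uniformly. The identity $d\im f_{\beta\gamma}=d^c\re f_{\beta\gamma}$ holds exactly. For real functions $p$ and $\chi$, the forms $d^cp\wedge d\chi$ and $-dp\wedge d^c\chi$ have the same $(1,1)$-part. Integrating by parts, we obtain
\begin{align*}
T(\xi_i(c))&=\sum T(\im f_{\beta\gamma}\,d\chi_\beta\wedge d\chi_\gamma)+o(1)M\\
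&=\sum T(\chi_\beta\,d\re f_{\beta\gamma}\wedge d^c\chi_\gamma)+o(1)M\\
&=-\sum T\big((u_\beta-u_\gamma)\,d(\chi_\beta d^c\chi_\gamma)\big)+o(1)M\\
&=\sum_\gamma T(\chi_\gamma\,dd^cu_\gamma)+o(1)M,
\end{align*}
where $o(1)$ does not depend on $T$. The last sum is at least $C^{-1}M'$, where $M'=\sum_\gamma T(\chi_\gamma dd^c|z^\gamma|^2)$.

It remains to show that $M\leq CM'$. Let $x\in Z$ lie in the support of $\chi_\alpha$, and choose $\gamma$ with $\chi_\gamma(x)>0$. Choose a smooth function $\psi\geq0$ of $z^\gamma$, equal to $1$ near $x$ and compactly supported in $U_\alpha\cap\{\chi_\gamma>0\}$. On $X_i$,
$$T(\psi\,dd^c|z^\alpha|^2)=T(|z^\alpha|^2dd^c\psi)\leq C\,T(\chi_\gamma dd^c|z^\gamma|^2).$$
Finitely many such neighborhoods cover the supports. Thus
$$T(\xi_i(e))\geq\big(C^{-1}-C|e-c|-o(1)\big)M,$$
and the proposition follows.
\end{proof}

\medskip

\noindent{\it \large Finiteness.} Theorem \ref{main2} and Theorem \ref{bounded} imply Theorem \ref{main1}, because the members of a smooth path of complex structures are deformation equivalent by Kuranishi's theorem. We prove the two theorems together.

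\begin{proof}[Proof of Theorems \ref{main1} and \ref{main2}]
The canonical bundle of a Calabi-Yau manifold has finite order \cite{Be}. In Steps 1--3 we prove Theorem \ref{main2} for manifolds on which this order is a fixed number $m$. In Step 4 we bound $m$.

\medskip

\noindent{\it Step 1.} Suppose there are $\kappa$-noncollapsed manifolds $\check X_i$ of diameter one for which the conclusion fails with $D=i$. Let $X_i\rightarrow\check X_i$ be the cyclic cover of degree $m$ which trivializes the canonical bundle. Its diameter is at most $2m$. So we may assume that $X_i\rightarrow Z$ is a convergent sequence with $Z$ compact, and that the deck transformations converge to an action of $G=\ZZ/m$ by holomorphic isometries.

By Theorem \ref{local}(c) and the regularization theorem of Varouchas \cite{Va} (see also \cite{FN}), there is a K\"ahler form $\theta$ on $Z$ with $\theta-\omega=dd^cw$, where $w$ is continuous and $dw\in L^2$. We use the construction above for this $\theta$. Let $\bar\xi_i(e)$ and $\bar\xi(e)$ be the $G$-averages of $\xi_i(e)$ and $\xi(e)$. They also satisfy (\ref{bound}). By (\ref{derham}), the bounded form $\bar\xi(c)-\omega$ is the differential of an $L^2$ form. So (Z2) and Stokes' theorem give
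\begin{equation}\label{stokes}
\int_\cR(\bar\xi(c)-\omega)\wedge P=0
\end{equation}
for every bounded closed $(2n-2)$-form $P$ on $\cR$. In particular $\int_\cR\bar\xi(c)^n=\int_\cR\omega^n>0$.

\medskip

\noindent{\it Step 2.} Let $\sigma_i(e)$ be the $L^2$ projection of $\bar\xi_i(e)$ to the space of parallel $2$-forms on $X_i$. Parallel forms of unit length subconverge to parallel forms on $\cR$, so (\ref{stokes}) gives $\sigma_i(c)-\omega_i\rightarrow0$. Hence
$$|\sigma_i(e)-\omega_i|\leq C|e-c|+o(1).$$

A parallel $2$-form $\sigma=g_i(A\cdot,\cdot)$ close to $\omega_i$ determines the parallel orthogonal complex structure $J_\sigma=A(-A^2)^{-1/2}$. It is close to $J_i$, and $\sigma$ is of type $(1,1)$ for it. The segment from $\omega_i$ to $\sigma$ gives a smooth path from $J_i$ to $J_\sigma$. The canonical bundle stays trivial along the path, since its holonomy is a continuous family of characters of a compact group. If $\sigma$ is $G$-invariant, the path descends to $\check X_i$. If in addition $h^{2,0}(\check X_i)=0$, then $A$ commutes with $J_i$ and $J_\sigma=J_i$.

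Take $\sigma=\sigma_i(e)$. The harmonic representative of $[\bar\xi_i(e)]$ is $\sigma+\zeta$, where $\zeta$ is orthogonal to all parallel forms. The $(2,0)$-part of $\zeta$ with respect to $J_\sigma$ is holomorphic, hence parallel by Bochner's theorem, hence zero. So $[\bar\xi_i(e)]$ is of type $(1,1)$ for $J_\sigma$.

\medskip

\noindent{\it Step 3.} Choose rational cocycles $c_k\rightarrow c$, and integers $q_k>0$ such that $q_kc_k$ is integral. Let $J_{i,k}$ be the complex structure determined by $\sigma_i(c_k)$. By the transfer map, $mq_k[\bar\xi_i(c_k)]$ is the pull-back of an integral class on $\check X_i$. By Step 2, this is the Chern class of a holomorphic line bundle $L_{i,k}$ on $(\check X_i,J_{i,k})$. By (\ref{bound}) and Step 1, for each large $k$ there is $D_k$ such that
$$0<L_{i,k}^n\leq D_k\quad\text{for all large }i.$$

Choose $i(k)\geq D_k$ increasing so fast that this holds for $i=i(k)$ and that $|J_{i(k),k}-J_{i(k)}|\rightarrow0$. After passing to a subsequence, the manifolds $(X_{i(k)},g_{i(k)},J_{i(k),k})$ form a convergent sequence with the \emph{same} limit $(Z,g,J)$. Apply Proposition \ref{nef} to this new sequence. For large $k$, the class $[\xi_{i(k)}(c_k)]$ is nonnegative on all closed positive currents of bidimension $(1,1)$ for $J_{i(k),k}$. The same is true of its $G$-average. By Theorem \ref{DP}, $L_{i(k),k}$ is nef and big and $(\check X_{i(k)},J_{i(k),k})$ is projective. Its degree is at most $D_k\leq i(k)$, which contradicts the choice of $\check X_{i(k)}$.

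Both theorems are now proved for each fixed $m$.

\medskip

\noindent{\it Step 4.} Let $X_i$ be $\kappa$-noncollapsed Calabi-Yau manifolds of diameter one. We show that the order of $K_{X_i}$ is bounded along a subsequence. The group $\pi_1(X_i)$ is generated by the elements which move a base point $x$ of the universal cover by less than $3$, with relations of length three. Anderson \cite{An} bounds the number of these generators. So we may assume that $\pi_1(X_i)$ is a fixed group $\Gamma$ with fixed generators. Its word length satisfies $|\gamma|\leq C(1+d(x,\gamma x))$.

The universal cover is an isometric product $\CC^k\times M_i$, where $M_i$ is compact and has trivial canonical bundle \cite{Be}. Fix a subgroup $\Gamma'\simeq\ZZ^{2k}$ of finite index in $\Gamma$. It acts on $\CC^k$ as an abelian crystallographic group, hence as a lattice of translations. For $\gamma\in\Gamma'\setminus\{1\}$ the translation length is
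$$\lim_{l\rightarrow\infty}\frac{d(x,\gamma^lx)}l\geq C^{-1}\lim_{l\rightarrow\infty}\frac{|\gamma^l|}l,$$
which has a positive lower bound independent of $\gamma$ and $i$. So the covolume of the lattice is bounded below. Its product with $\Vol M_i$ equals $[\Gamma:\Gamma']\Vol X_i$, so $\Vol M_i$ is bounded above. Unit balls in the universal cover have volume at least $\kappa$, so unit balls in $M_i$ have volume bounded below. Hence the $M_i$ have bounded diameter and are uniformly noncollapsed.

By the case $m=1$, the Betti numbers of $M_i$ are bounded. An element of $\Gamma'$ multiplies the holomorphic volume form of $M_i$ by a root of unity. This number is an eigenvalue of an integer matrix of bounded size, so its order is bounded. Since $\Gamma'$ has fixed index, the order of $K_{X_i}$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
The Ricci-flat case is Theorem \ref{main1}. Otherwise one of $\pm K_X$ is ample, and $|K_X^n|\leq C\Vol X\leq C(n,d)$ by volume comparison. Such manifolds form a bounded family by \cite{KMa}.
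\end{proof}

\medskip

\noindent{\it \large Transitions.} We now prove Theorem \ref{main4}. The proof shows that its conclusions hold for every convergent sequence $X_i\rightarrow Z$ of strict Calabi-Yau manifolds with $Z$ compact.

\begin{proof}[Proof of Theorem \ref{main4}]
\noindent{\it Step 1.} Take $\theta$ as in Step 1 of the previous proof. Let $\mu:W\rightarrow Z$ be a projective resolution, so $W$ is K\"ahler. By Lemma \ref{fibre}, $H^1(W,\RR)=H^1(Z,\RR)$, and $H^2(Z,\RR)$ consists of the classes on $W$ which vanish on contracted curves.

For a $1$-cocycle $e$, the closed form $\sum e_{\alpha\beta}\chi_{\alpha,i}\,d\chi_{\beta,i}$ is exact on $X_i$. So its limit has no periods on $\cR$. As $H^1(W,\RR)\rightarrow H^1(\cR,\RR)$ is injective, $h^{1,0}(W)=0$.

Suppose $W$ has a nonzero holomorphic $2$-form. Its real part defines a class $e$ on $Z$, and the quadratic form $x\mapsto x^2\cdot c^{n-2}$ is positive definite on the plane spanned by $c$ and $e$. By (\ref{bound}) and (\ref{stokes}), this form is the limit of $x\mapsto\int\xi_i(x)^2\wedge\omega_i^{n-2}$. This contradicts the Hodge index theorem on $X_i$, since $h^{2,0}(X_i)=0$. So $h^{2,0}(W)=0$.

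Holomorphic forms on $\cR$ extend to $W$ by \cite{KS}. Hence $\cR$ has no nonzero parallel $1$-form. Also $H^2(Z,\OO_Z)=0$, so the K\"ahler space $Z$ has an integral K\"ahler class and is projective by the Kodaira-Grauert theorem. Together with Theorem \ref{local}, this proves (a).

\medskip

\noindent{\it Step 2.} Now let $L$ be an ample line bundle on $Z$, and let $\theta$ be the curvature of a smooth positive metric on $L$. We choose the data (i)--(iii) so that $L$ has transition functions $e^{f_{\alpha\beta}}$ and metric $e^{-2u_\alpha}$. Then $c/2\pi$ is integral. On $X_i$ the holomorphic functions
$$\ve_{\alpha\beta\gamma}=f_{\alpha\beta}+f_{\beta\gamma}+f_{\gamma\alpha}-\sqrt{-1}c_{\alpha\beta\gamma}$$
tend to zero in $C^1$. Put
$$\tilde f_{\alpha\beta}=f_{\alpha\beta}-\sum_\gamma\chi_\gamma\ve_{\alpha\beta\gamma},\qquad b_\alpha=\sum_\beta\chi_\beta\,\dbar\tilde f_{\alpha\beta}.$$
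The functions $e^{\tilde f_{\alpha\beta}}$ define a smooth line bundle $L_i$ with Chern class $[\xi_i(c)]/2\pi$, and $b_\alpha-b_\beta=\dbar\tilde f_{\alpha\beta}$. Both $b_\alpha$ and the global $(0,2)$-form $\zeta=\dbar b_\alpha$ tend to zero uniformly.

Since $h^{0,2}(X_i)=0$, we can solve $\dbar b=\zeta$, $\dbar^*b=0$. The Bochner formula gives $\|\nabla b\|_{L^2}\rightarrow0$. Then $\|b\|_{L^2}\rightarrow0$ too. Otherwise $b/\|b\|_{L^2}$ would subconverge to a parallel form on $\cR$, which is nonzero because the Sobolev inequality prevents concentration near $\cS$. Moser iteration for $\nabla^*\nabla b=2\dbar^*\zeta$ now gives $\sup|b|\rightarrow0$.

The operators $\dbar-(b_\alpha-b)$ make $L_i$ a holomorphic line bundle. It is nef and big by Proposition \ref{nef}, (\ref{derham}), (\ref{bound}) and Theorem \ref{DP}. Give it the metric $|s|^2=\sum\chi_\alpha e^{-2u_\alpha}|s_\alpha|^2$. In the local frames, the Chern connection forms are uniformly bounded and converge on $\cR$ to those of $L$.

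\medskip

\noindent{\it Step 3.} Fix $k\geq1$. The bound on the connection forms and the Bochner formula for $Ric=0$ give
\begin{equation}\label{garding}
\|\nabla\alpha\|\leq C\big(\|\dbar\alpha\|+\|\dbar^*\alpha\|+\|\alpha\|\big)
\end{equation}
for $L_i^k$-valued $(0,q)$-forms, $q\leq1$. So a sequence for which the right side is bounded subconverges in $L^2$, without loss of norm.

We claim that $\|\alpha\|\leq C(\|\dbar\alpha\|+\|\dbar^*\alpha\|)$ for $q=1$ and large $i$. Otherwise there is a nonzero $L^k$-valued $(0,1)$-form $\alpha\in W^{1,2}(\cR)$ with $\dbar\alpha=\dbar^*\alpha=0$. By truncation and (Z2), it is a $W^{1,2}$ limit of compactly supported forms. The Bochner-Kodaira inequality and $\theta>0$ then give $\alpha=0$, a contradiction.

A section of $L^k$ on $Z$ gives, by local lifts and the partition of unity, smooth sections of $L_i^k$ whose $\dbar$ tends to zero. By the claim, it is the limit of holomorphic sections of $L_i^k$, locally uniformly on $\cR$. Conversely, by (\ref{garding}), orthonormal holomorphic sections of $L_i^k$ subconverge to orthonormal holomorphic sections on $\cR$, and these extend to the normal variety $Z$. Hence $h^0(X_i,L_i^k)=h^0(Z,L^k)$ for large $i$. By Kawamata-Viehweg vanishing, both sides are polynomials in $k\geq1$ of degree $n$. So for large $i$ they agree for all $k\geq1$.

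\medskip

\noindent{\it Step 4.} By the base point free theorem, $L_i$ is the pull-back of an ample line bundle under a crepant birational morphism $X_i\rightarrow Y_i$ to a Calabi-Yau variety. By \cite{Ko}, there is $k=k(n)$ such that the $k$-th power of any ample line bundle on an $n$-dimensional Calabi-Yau variety is very ample. Embed $Z$ by a basis of $H^0(Z,L^k)$, and embed $Y_i$ by the bases converging to it from Step 3. The varieties $Y_i$ and $Z$ have the same Hilbert polynomial. Any limit of the $Y_i$ in the Hilbert scheme contains $\cR$, so it contains the reduced scheme $Z$. It has the Hilbert polynomial of $Z$, so it equals $Z$. This proves (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{main5}]
Volume and diameter are continuous along the path $Z_t$ \cite{CC}. So there is $\kappa>0$ such that each $Z_t$ is a limit of $\kappa$-noncollapsed strict Calabi-Yau manifolds. By Theorem \ref{main1}, these belong to finitely many types $\mathfrak d_1,\dots,\mathfrak d_l$, which include the types of the two end points. Let $I_j$ be the set of $t$ for which $Z_t$ is a limit of strict Calabi-Yau manifolds of type $\mathfrak d_j$. These sets are closed by a diagonal argument, and they cover $[0,1]$. So the types of the end points are linked by a chain in which consecutive sets $I_j$ meet. If $t\in I_j\cap I_{j'}$, then both types are incident to $Z_t$ by Theorem \ref{main4}.
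\end{proof}

\medskip

\noindent{\it \large Discussions.} Theorem \ref{main1} does not settle Yau's finiteness question, but it turns it into a metric one. There are finitely many deformation types in dimension $n$ if and only if there is $\kappa(n)>0$ such that each type contains a $\kappa(n)$-noncollapsed Ricci-flat K\"ahler metric. By Cheng's estimate $\lambda_1\leq C(n)\diam^{-2}$, Theorem \ref{main1} also gives finiteness when the volume and the first eigenvalue of the Laplacian are bounded below. For Calabi-Yau manifolds, this removes the curvature bound from the application of Cheeger's theorem to string compactifications proposed by Acharya and Douglas \cite{AD}.

Our argument uses $Ric=0$ in Lemma \ref{bochner} and in the change of complex structure, and it gives no explicit value for $D(n,\kappa)$. We expect that a lower Ricci bound suffices for finiteness.

\begin{conjecture}
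Given $n$, $d$ and $v>0$, there are only finitely many deformation types of compact K\"ahler $n$-folds with $Ric\geq-1$, $\diam\leq d$ and $\Vol\geq v$.
\end{conjecture}

\end{document}
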